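\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\slack}{\operatorname{slack}}
\newcommand{\nz}[1]{\|#1\|_{\Z}}
\newcommand{\rnd}[1]{\lfloor #1\rceil}

\title{The Fourier Transform of Subset Sums\\ and Faster Integer Programming with Few Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
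We consider integer programs $Ax=b$, $0\le x\le u$, with $m$ equations and coefficients of absolute value at most $\Delta$. Without the upper bounds, such programs can be solved in time $(m\Delta)^{O(m)}$ times a polynomial in the input length. With them, the best known factor has been $(m\Delta)^{O(m^2)}$, due to Eisenbrand and Weismantel. It has been open whether the exponent can be lowered to $m^{2-\eps}$, even for $0/1$ matrices. We show that it can.

\smallskip
{\bf Integer Programming.} We give a deterministic algorithm that finds a solution, or reports that none exists, in time $(2m\Delta)^{O(m^{3/2})}$ times a polynomial in the input length.

\smallskip
{\bf Parameterized Algorithms.} We obtain running time $2^{O(m^{3/2}\log m)}\poly(n)$ for Closest String with $m$ binary strings, Discrepancy Minimization with $m$ sets, and Set Multi-Cover and Set Multi-Packing with $m$ elements. Rohwedder and W\k{e}grzycki had shown that either all of these problems admit a subquadratic exponent or none does.

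\smallskip
The proof rests on the sparsity of the Fourier transform of a random subset sum of the columns. If the transform has a single peak, then every lattice point near the mean is a subset sum. Any further peak yields a new equation that sharply reduces the largest subdeterminant. Right-hand sides near the boundary of the linear relaxation are handled by a packing argument for Macbeath regions.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

Given $A\in\Z^{m\times n}$ with entries of absolute value at most $\Delta\ge1$, and vectors $b\in\Z^m$ and $u\in\Z_{\ge0}^n$, we wish to solve
\begin{equation}\label{eq:ip}
Ax=b,\qquad 0\le x\le u,\qquad x\in\Z^n .
\end{equation}
We think of $m$ as small and of $n$ as large. The case $m=1$ contains Subset Sum, and many problems on strings and set systems take this form with $\Delta=1$. In this discussion we omit factors polynomial in the input length.

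Without upper bounds the complexity is well understood. Papadimitriou~\cite{Pap81} gave a pseudopolynomial algorithm for fixed $m$. Eisenbrand and Weismantel~\cite{EW20} obtained time $(m\Delta)^{O(m)}$, and Jansen and Rohwedder~\cite{JR23} improved the constant in the exponent. The Exponential Time Hypothesis rules out time $2^{o(m\log m)}$ for $0/1$ matrices~\cite{KPW20}.

With upper bounds, the algorithm of~\cite{EW20} takes time $(m\Delta)^{O(m^2)}$. It searches around a vertex of the linear relaxation by dynamic programming. A search of radius $K$ costs about $(K\Delta)^m$, and the nearest integer solution can be exponentially far away in $m$. This leads to two questions:
\begin{enumerate}
\item Can (\ref{eq:ip}) be solved in time $(m\Delta)^{O(m^{2-\eps})}$ for some $\eps>0$, at least when $\Delta=1$?
\item Can the quadratic exponent be avoided for the combinatorial problems modeled by (\ref{eq:ip})? A prominent example is Closest String with $m$ strings, for which time $m^{O(m^2)}$ is known~\cite{KKM20}.
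\end{enumerate}
Rohwedder and W\k{e}grzycki~\cite{RW25} highlighted the first question as open. For constant $\Delta$, they proved it equivalent to the second question for each of four problems listed below.

\subsection{Our Results}

We answer both questions affirmatively.

\paragraph{Integer Programming.} Let $|I|$ denote the length of the input.

\begin{theorem}[Integer Programs with Few Constraints]\label{thm:main}
There is a deterministic algorithm that finds a solution of (\ref{eq:ip}), or reports that there is none, in time $(2m\Delta)^{O(m^{3/2})}\cdot\poly(|I|)$. Within the same bound it maximizes any objective $w\cdot x$ with $w\in\Z^n$ and $\|w\|_\infty\le(2m\Delta)^m$.
\end{theorem}

To our knowledge, no exponent $O(m^{2-\eps})$ was previously known, even when $A$ and $x$ are binary.

\paragraph{Parameterized Algorithms.} The four problems of~\cite{RW25} are as follows.
\begin{itemize}
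\item \emph{Binary Closest String:} given $m$ strings in $\{0,1\}^n$, find a string that minimizes the largest Hamming distance to them.
\item \emph{Discrepancy Minimization:} given $m$ subsets of $[n]$, find a two-coloring of $[n]$ that minimizes the largest imbalance of a set.
\item \emph{Set Multi-Cover} and \emph{Set Multi-Packing:} given $n$ subsets of $[m]$, find a smallest (largest) subfamily that covers every element at least (at most) a prescribed number of times.
\end{itemize}

\begin{corollary}\label{cor:apps}
Each of these problems can be solved exactly in deterministic time $2^{O(m^{3/2}\log m)}\poly(n)$.
\end{corollary}

\paragraph{Structure of Solutions.} Both results follow from a proximity statement. One vertex of the relaxation may be exponentially far from all solutions, but a moderately long list of points comes much closer.

\begin{theorem}[List Proximity]\label{thm:list}
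Suppose that $u=(1,\dots,1)$, that $A$ has no zero column, and that $n\le(2m\Delta)^{5m}$. In time $(2m\Delta)^{O(m^{3/2})}$ one can compute a list of points of $\{0,1\}^n$ with the following property. If (\ref{eq:ip}) is feasible, then some solution is within Hamming distance $(2m\Delta)^{O(\sqrt m)}$ of a point in the list.
\end{theorem}

\subsection{Our Approach and Techniques}

We measure progress by the largest subdeterminant of the columns whose values are still undecided, suitably normalized. We call it the \emph{index}. It starts below $(2m\Delta)^m$ and is never less than $1$. Each step of our algorithm divides it by $L=(2m\Delta)^{\Theta(\sqrt m)}$, so there are $O(\sqrt m)$ steps.

\paragraph{Sparsity of the Fourier Transform.} Our starting point is the work of Diakonikolas, Kane and Stewart~\cite{DKS16} on Poisson multinomial distributions. They bound the Fourier transform of a sum of independent vectors factor by factor, and conclude that it is negligible outside a small explicit set. Individual probabilities can then be read off from that set.

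We apply this to a random subset sum of the columns. The summands in~\cite{DKS16} are standard basis vectors, whereas ours are arbitrary, so the transform can have additional peaks. We call them \emph{resonances}. Suppose that the right-hand side lies deep inside the zonotope $A[0,1]^n$. If there is no resonance, Fourier inversion shows that a few reserved columns can repair the error made in rounding a fractional solution. If there is a resonance $\xi$, we append the row obtained by rounding $\xi^{\mathsf T}A$, and guess its right-hand side. The new row is almost a linear combination of the old ones, but not exactly. This divides the index by $L$.

\paragraph{Right-Hand Sides near the Boundary.} If the right-hand side is close to a facet, then the columns that point far out of that facet are nearly determined, and we can freeze them. There are two possibilities for the other columns. They may all be parallel to the facet. This can happen $m$ times in a row, but it needs no step of the algorithm, because a point of a polytope determines the face it lies on. Otherwise they span the whole space while lying in a thin slab, and again the index is divided by $L$.

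\paragraph{Sharing the Guesses.} After freezing, the sum of the remaining columns is uncertain. Guessing it afresh would cost $L^{\Omega(m)}$ per step and bring back the exponent $m^2$. Instead, each subproblem carries a whole window of possible sums. We divide this window among the children using Macbeath regions, which become disjoint after shrinking by a factor $O(m)$. The total size of all windows thus grows only by $(2m\Delta)^{O(m)}$ per step. We pay $L^{O(m)}$ once and $(2m\Delta)^{O(m)}$ in each of $O(\sqrt m)$ steps, which gives the exponent $m^{3/2}$.

\subsection{Related and Prior Work}

The closest algorithm is that of~\cite{EW20}. We use its proximity theorem for preprocessing, and its dynamic program for the final search. Closest String with few strings was first treated by integer programming in~\cite{GNR03}.

Proving that a solution exists by Fourier inversion has a long history. Examples include dense Subset Sum~\cite{GM91}, integer points in polytopes~\cite{BH10}, designs~\cite{KLP17} and discrepancy~\cite{HR19}. These results need hypotheses that control the peaks of the transform. We have no such hypothesis, and use the unwanted peaks to make progress. Rounded rows are related to Gomory's group relaxation~\cite{Gom69} and to Freiman homomorphisms. Dissociated sets and the lower bound on the measure of a Bohr set are standard in additive combinatorics~\cite{TV06}. Macbeath regions were introduced in~\cite{Mac52}, and their use for packing and covering goes back to~\cite{ELR70}; see also~\cite{AM18}. We prove the versions that we need.

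\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:fourier} contains the Fourier analysis, and Section~\ref{sec:geom} the geometry. We prove Theorem~\ref{thm:list} in Section~\ref{sec:alg}, and deduce the other results in Section~\ref{sec:apps}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} For real $s$, let $\rnd{s}$ be the nearest integer, with ties rounded down. Put $\nz{s}=|s-\rnd{s}|$ and $e(s)=\exp(2\pi i s)$.

\paragraph{Parameters.} Let
\[
\beta=2m\Delta,\qquad T=\lceil\sqrt m\,\rceil,\qquad D=m+T,\qquad H=\Delta D^T .
\]
Let $q$ be the least positive integer with $2^{q+1}>(2(q+1)H+1)^D$. Then $q=O(m^{3/2}\log\beta)$. Set
\[
L=4q^2\beta^T,\quad \delta=\frac1{DL},\quad \rho=\delta^{-6},\quad k_t=\rho(5q^2)^t,\quad R_0=2k_T,\quad R=\frac{2R_0}{\delta},\quad K=3DR .
\]
Both $H$ and $K$ are at most $\beta^{O(\sqrt m)}$.

\paragraph{Columns.} A \emph{column family} $C=(c_j)_{j\in U}$ consists of nonzero vectors in $\Z^d$, where $d\le D$, with entries of absolute value at most $H$. Repetitions are allowed. For $J\subseteq U$ we write $Cz_J=\sum_{j\in J}z_jc_j$. We write $\spn J$ and $\rk J$ for the span and rank of the columns in $J$.

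\paragraph{Zonotopes.} Let $Z(J)=\{Cz_J: z\in[0,1]^J\}$. For $\theta\in\R^d$, put $\sigma^\theta_j=1$ if $\theta\cdot c_j>0$, and $\sigma^\theta_j=0$ otherwise. For $z\in[0,1]^J$ define
\begin{equation}\label{eq:slack}
\slack_J(\theta,z)=\max_{p\in Z(J)}\theta\cdot p-\theta\cdot Cz_J=\sum_{j\in J}|\theta\cdot c_j|\,|z_j-\sigma^\theta_j| .
\end{equation}
For $\eta\in\R^d$ let $G_\eta=\{j\in U:\eta\cdot c_j=0\}$. This set contains every column in its span. The face of $Z(U)$ that maximizes $\eta$ is $F_\eta=C\sigma^\eta_U+Z(G_\eta)$. A point $z\in[0,1]^U$ has $Cz_U\in F_\eta$ if and only if it agrees with $\sigma^\eta$ outside $G_\eta$. The relative interior of $Z(J)$ is the image of the open cube $(0,1)^J$.

\paragraph{The Index.} For $V\subseteq U$, let $\ind(V)$ be the maximum, over bases $B\subseteq V$ of $\spn V$, of the index in $\Z^d\cap\spn V$ of the lattice generated by $B$. Equivalently, it is the largest value of $|\det B|$ in coordinates given by a basis of the lattice $\Z^d\cap\spn V$. We put $\ind(\emptyset)=1$.

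If $V'\subseteq V$, then $1\le\ind(V')\le\ind(V)$. Indeed, a basis from $V'$ extends to a basis from $V$, and the first quotient group embeds in the second. For the columns of $A$, Hadamard's inequality bounds the index by $(\sqrt m\Delta)^m<\beta^m$.

\paragraph{Windows.} A \emph{window} is a nonempty compact convex set $N=-N$ in $\R^d$, possibly of lower dimension. Let $\#N=|N\cap\Z^d|\ge1$. For all $g\in\R^d$ and $\lambda\ge1$,
\begin{equation}\label{eq:count}
|(g+\lambda N)\cap\Z^d|\le(4\lambda+1)^d\,\#N .
\end{equation}
To see this, cover $\lambda N$ by $(4\lambda+1)^d$ translates of $N/2$, using the usual volume argument in the span of $N$. Any two integer points in one translate differ by an integer point of $N$.

\section{The Fourier Transform of Random Subset Sums}\label{sec:fourier}

We first show that, after a few columns are discarded, a column family is generated by each of many small disjoint sets. This forces the Fourier transform of a random subset sum to be sparse. We then treat the two possible shapes of its effective support.

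\subsection{Disjoint Generating Sets}

A \emph{signed sum} is a linear combination with coefficients in $\{0,\pm1\}$. A set of columns is \emph{dissociated} if no nontrivial signed sum of them vanishes. By the choice of $q$, any $q+1$ columns have two equal subset sums. So dissociated sets have size at most $q$.

For $G\subseteq U$ let $G^{(0)}=G$. For $i\ge1$, the $i$-th \emph{layer} is a maximal dissociated subset of $G^{(i-1)}$, chosen greedily in the order of the indices. Removing it leaves $G^{(i)}$. By maximality, every column in $G^{(i-1)}$ is a signed sum of the $i$-th layer. Once $G$ is exhausted, all further layers are empty.

\begin{lemma}\label{lem:layers}
For every integer $h\ge1$ there is an $i\in\{0,h,\dots,qh\}$ such that every column in $G^{(i)}$ is a signed sum of at most $q$ columns in $G^{(i+h)}$.
\end{lemma}
\begin{proof}
Otherwise, for each $s=0,\dots,q$ pick $j_s\in G^{(sh)}$ that has no such representation in $G^{((s+1)h)}$. In particular $j_s\notin G^{((s+1)h)}$, so these $q+1$ indices are distinct. Some nontrivial signed sum of their columns vanishes. Its first nonzero term is then a signed sum of at most $q$ later ones, a contradiction.
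\end{proof}

\subsection{A Single Peak Gives All Nearby Lattice Points}

\begin{definition}
A vector $\xi\in\R^d$ is a \emph{resonance} of $V\subseteq U$ if $\nz{\xi\cdot c_j}\le\delta$ for all $j\in V$, and there is no $\zeta\in\R^d$ with $\zeta\cdot c_j=\rnd{\xi\cdot c_j}$ for all $j\in V$.
\end{definition}

Adding an integer vector to a resonance gives another resonance.

\begin{proposition}\label{prop:fourier}
Let $E_1,\dots,E_\rho\subseteq V$ be disjoint sets of size at most $q$, with union $E$. Suppose that for each $l$, every column in $V$ is an integer combination of $E_l$ whose coefficients have $\ell_1$-norm at most $q^2$. Suppose also that $V$ has no resonance.

Let $\mu=\frac12\sum_{j\in E}c_j$, and let $s$ be a point of the lattice generated by $V$ such that
\[
s-\mu=\sum_{j\in V}\alpha_jc_j\qquad\text{with}\qquad\sum_{j\in V}|\alpha_j|\le Dq^2/2 .
\]
Then $s=CX_E$ for some $X\in\{0,1\}^E$.
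\end{proposition}
\begin{proof}
We may assume $V\ne\emptyset$. Let $W=\spn V$, and let $\Lambda^*\subseteq W$ be the dual of the lattice generated by $V$. Give the torus $W/\Lambda^*$ its uniform probability measure. For $X$ uniform in $\{0,1\}^E$, Fourier inversion gives
\[
\Pr[CX_E=s]=\int_{W/\Lambda^*}f(\xi)\,d\xi,\qquad f(\xi)=e(\xi\cdot(\mu-s))\prod_{j\in E}\cos(\pi\,\xi\cdot c_j).
\]
The function $f$ is $\Lambda^*$-periodic, since it is the expectation of $e(\xi\cdot(CX_E-s))$. Put $a=1/\delta\ge4q^2$, and
\[
\Omega=\{\xi\in W/\Lambda^*:\nz{\xi\cdot c_j}\le\delta\text{ for all }j\in V\}.
\]

\emph{The transform is negligible outside $\Omega$.} If $\xi\notin\Omega$, then each $E_l$ contains a column with $\nz{\xi\cdot c_j}>\delta/q^2$. Since $|\cos\pi v|\le\exp(-4\nz{v}^2)$, we get
\[
|f(\xi)|\le\exp(-4\rho\delta^2/q^4)\le\exp(-64a^2).
\]

\emph{There is no cancellation inside $\Omega$.} As $V$ has no resonance, each class in $\Omega$ has a representative $\xi$ with $|\xi\cdot c_j|=\nz{\xi\cdot c_j}\le\delta$ for all $j\in V$. For this representative all the cosines are positive, and $|\xi\cdot(\mu-s)|\le\delta Dq^2/2\le1/8$. Hence
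\[
\mathrm{Re}\,f(\xi)\ge2^{-1/2}\prod_{j\in E}\cos(\pi\nz{\xi\cdot c_j})>0 .
\]

\emph{The peak has enough mass.} Let $\gamma=\delta/(\rho q^3)\ge a^{-9}$. Let $\Omega_0$ be the set of $\xi$ with $\nz{\xi\cdot c_j}\le\gamma$ for all $j\in E_1$. Consider the homomorphism $\xi\mapsto(\xi\cdot c_j)_{j\in E_1}$ into $(\R/\Z)^{E_1}$. By averaging, some cube of side $\gamma$ has a preimage of measure at least $\gamma^q$. A translate of this preimage lies in $\Omega_0$, so $\Omega_0$ has measure at least $a^{-9q}$.

On $\Omega_0$ we have $\nz{\xi\cdot c_j}\le\delta/(\rho q)$ for all $j\in V$. Thus $\Omega_0\subseteq\Omega$. As $|E|\le\rho q$, the product of the cosines is at least $1/2$ there. Combining the three estimates,
\[
\Pr[CX_E=s]\ge\tfrac13a^{-9q}-\exp(-64a^2)>0,
\]
where we used $q\le a$ and $\ln a\le a$.
\end{proof}

\subsection{A Further Peak Reduces the Index}

\begin{lemma}\label{lem:lift}
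Suppose that $d<D$ and that $\xi$ is a resonance of $V$. Then the vectors $(c_j,\rnd{\xi\cdot c_j})\in\Z^{d+1}$, $j\in V$, have index at most $\ind(V)/L$.
\end{lemma}
\begin{proof}
Let $W=\spn V$ have dimension $\kappa$. The new coordinate is not a linear function of the old ones, so the new vectors span $W\times\R$. The integer points of this space form the lattice $(W\cap\Z^d)\times\Z$.

Write a basis chosen from the new vectors in coordinates for this lattice. By a row operation we may replace its last row by $(\rnd{\xi\cdot c_j}-\xi\cdot c_j)_j$, whose entries have absolute value at most $\delta$. Expand the determinant along this row. Each cofactor has absolute value at most $\ind(V)$. So the determinant has absolute value at most $(\kappa+1)\delta\ind(V)\le\ind(V)/L$.
\end{proof}

\section{Zonotopes near Their Boundary}\label{sec:geom}

Fix a column family and write $Z=Z(U)$. For $r\in Z$, the \emph{Macbeath region} at $r$, centered at the origin, is the window
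\[
M(r)=\{v\in\R^d: r+v\in Z\text{ and }r-v\in Z\}.
\]
Let $\|\cdot\|_r$ be the norm on the span of $M(r)$ whose unit ball is $M(r)$. We show that these regions pack well, and that columns of large norm are nearly determined by $r$. We then give our second way of reducing the index.

\subsection{Packing Macbeath Regions}

\begin{lemma}\label{lem:mac}
If $0<\eps<1$ and $r'\in r+\eps M(r)$, then $(1-\eps)M(r)\subseteq M(r')\subseteq(1+\eps)M(r)$.
\end{lemma}
\begin{proof}
Write $r'=r+\eps v$ with $v\in M(r)$. The inclusions follow from the convexity of $Z$ and the identities
\[
r'\pm(1-\eps)p=\eps(r+v)+(1-\eps)(r\pm p),\qquad r\pm\frac{p}{1+\eps}=\frac{(r'\pm p)+\eps(r-v)}{1+\eps}.\qedhere
\]
\end{proof}

Let $N$ be a window, let $g\in\R^d$, and put $B(r)=M(r)\cap N$. The \emph{candidates} are the integer points of $Z\cap(g+2N)$. We say that $r$ \emph{covers} $r'$ if $r'-r\in B(r)/2$. Scan the candidates in any order, and call a candidate a \emph{center} if no earlier center covers it. Then every candidate is covered by a center.

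\begin{lemma}\label{lem:pack}
We have $\sum_{r}\#(5D\cdot B(r))\le(2613D)^d\,\#N$, where the sum is over the centers.
\end{lemma}
\begin{proof}
We claim that the sets $r+B(r)/10$ are disjoint. Suppose that $p=r+v=r'+v'$, where $r'$ is a later center than $r$, $v\in B(r)/10$ and $v'\in B(r')/10$. Lemma~\ref{lem:mac} gives $M(r')\subseteq\frac{10}9M(p)\subseteq\frac{11}9M(r)$. Hence $r'-r=v-v'\in B(r)/2$, and $r$ covers $r'$. This is a contradiction.

These disjoint sets lie in $g+3N$, and the centers are integer points. By (\ref{eq:count}), $\sum_r\#(B(r)/10)\le13^d\,\#N$. By (\ref{eq:count}) again, $\#(5D\cdot B(r))\le(200D+1)^d\,\#(B(r)/10)$.
\end{proof}

\subsection{Columns of Large Norm Are Nearly Determined}

\begin{lemma}\label{lem:fiber}
Let $z,z'\in[0,1]^U$ satisfy $Cz_U=r$ and $Cz'_U\in r+M(r)$. Let $G$ be the set of columns in the span of $M(r)$. Then $z$ and $z'$ agree outside $G$, and
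\[
\sum_{j\in G}|z_j-z'_j|\,\|c_j\|_r\le3d .
\]
\end{lemma}
\begin{proof}
Let $F=F_\eta$ be the face of $Z$ that has $r$ in its relative interior. Then $r+M(r)\subseteq F$, and $M(r)$ spans $W=\spn G_\eta$. So $G=G_\eta$, and both $z$ and $z'$ equal $\sigma^\eta$ outside $G$.

Let $Q=\{\theta\in W:\theta\cdot(p-r)\le1\text{ for all }p\in F\}$ be the polar of $F-r$. It is compact and spans $W$, and $\|v\|_r=\max_{\theta\in Q}|\theta\cdot v|$ for $v\in W$. For $\theta\in Q$ we have $\slack_G(\theta,z)\le1$ and $\slack_G(\theta,z')\le2$. By (\ref{eq:slack}) and the triangle inequality,
\begin{equation}\label{eq:three}
\sum_{j\in G}|\theta\cdot c_j|\,|z_j-z'_j|\le3 .
\end{equation}
Choose a basis $\theta_1,\dots,\theta_\kappa\in Q$ of $W$ of largest determinant. By Cramer's rule, every point of $Q$ has coefficients in $[-1,1]$ in this basis. Hence $\|c_j\|_r\le\sum_l|\theta_l\cdot c_j|$. Summing (\ref{eq:three}) over the basis completes the proof.
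\end{proof}

\subsection{A Thin Slab Reduces the Index}

\begin{lemma}\label{lem:slab}
Let $\theta\in\spn V$ be normal to a facet of $Z(V)$, scaled so that $\max_{j\in V}|\theta\cdot c_j|=1$. Let $V_\theta=\{j\in V:|\theta\cdot c_j|\le\delta\}$. If $\theta\cdot c_j\ne0$ for some $j\in V_\theta$, then $\ind(V_\theta)\le\ind(V)/L$.
\end{lemma}
\begin{proof}
The columns of $V$ orthogonal to $\theta$ span a hyperplane of $\spn V$, because $\theta$ defines a facet. So the hypothesis implies that $\spn V_\theta=\spn V$.

Take any basis $b_1,\dots,b_\kappa$ from $V_\theta$, and a column $c=\sum_l\alpha_lb_l$ of $V$ with $|\theta\cdot c|=1$. Then $1\le\delta\sum_l|\alpha_l|$, so some $|\alpha_l|$ is at least $L$. Replacing $b_l$ by $c$ gives a basis from $V$ whose determinant is at least $L$ times as large in absolute value.
\end{proof}

\section{Constructing the List}\label{sec:alg}

In this section we prove Theorem~\ref{thm:list}. We may assume $\|b\|_\infty\le n\Delta$, since otherwise there is no solution. The algorithm explores a tree of depth $T$. A \emph{node} $(U,C,y,g,N)$ consists of:
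\begin{itemize}
\item a set $U\subseteq[n]$ of undecided variables;
\item a column family $C=(c_j)_{j\in U}$ in $\Z^d$, whose first $m$ rows are those of $A$;
\item estimates $y_j\in[0,1]$ for the variables $j\notin U$;
\item a point $g\in\R^d$ and a window $N\subseteq\R^d$.
\end{itemize}
Its candidates and centers are defined as in Section~\ref{sec:geom}. Let $\Xi_d$ be the set of points of $[0,1)^d$ whose first $m$ coordinates are multiples of $1/(4D\Delta)$ and whose other coordinates are multiples of $1/(4DH)$.

\bigskip
\noindent\fbox{\parbox{0.97\linewidth}{
{\bf Algorithm} {\tt Build-List}

Start from the root $U=[n]$, $C=A$, $g=b$, $N=[-K\Delta,K\Delta]^m$. Perform Step~1 at every node, and Steps~2 and~3 at every node of depth less than $T$.
\begin{enumerate}
\item {\bf Output.} For each candidate $r$, consider the polytope $\{z\in[0,1]^U:Cz_U=r\}$. Let $G$ be the set of coordinates that lie strictly between $0$ and $1$ at some point of it. Let $\sigma\in\{0,1\}^U$ be zero on $G$, and equal elsewhere to the value common to all its points.

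For each $0\le i\le n$ put $S=G^{(i)}$. For each $r'\in\frac12\Z^d$ with $\|r'-(r-C\sigma_U)\|_\infty\le KH$, find a vertex $z$ of $\{z\in[0,1]^S:Cz_S=r'\}$, if there is one. Form the point equal to $y$ outside $U$, to $\sigma$ on $U\setminus S$, and to $z$ on $S$. Round its coordinates and add it to the list.

\item {\bf Freeze.} For each center $r$, find a vertex $z$ of $\{z\in[0,1]^U:Cz_U=r\}$. Create a child with
\[
U'=\{j\in U:Rc_j\in M(r)\},\qquad g'=Cz_{U'},\qquad N'=5D\cdot B(r).
\]
It keeps the columns in $U'$, and extends $y$ by $y_j=z_j$ for $j\in U\setminus U'$.

\item {\bf Lift.} For each $\xi\in\Xi_d$, create a child with the same $U$ and $y$, and with
\[
c'_j=(c_j,\rnd{\xi\cdot c_j}),\qquad g'=(g,0),\qquad N'=N\times[-(n+K)H,(n+K)H].
\]
\end{enumerate}}}
\bigskip

At depth $t$ we have $d\le m+t\le D$, and all entries have absolute value at most $\Delta D^t\le H$. So every node does carry a column family.

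\subsection{Running Time}

\begin{lemma}\label{lem:time}
{\tt Build-List} runs in time $\beta^{O(m^{3/2})}$.
\end{lemma}
\begin{proof}
Give each node the weight $\#N\ge1$. The root has weight $(2K\Delta+1)^m=\beta^{O(m^{3/2})}$. By Lemma~\ref{lem:pack}, the children created in Step~2 have total weight at most $\beta^{O(m)}$ times that of their parent. For Step~3 the corresponding factor is at most
\[
(4D\Delta)^m(4DH)^T\,(2(n+K)H+1)=\beta^{O(m)} .
\]
So the total weight of the tree, and with it the number of nodes, is $\beta^{O(m^{3/2})}$.

Now consider one node. Its window lies in a box of half-width $(5D)^TK\Delta$ in the first $m$ coordinates, and $(5D)^T(n+K)H$ in each of at most $T$ others. So we can find the candidates by testing $\beta^{O(m^{3/2})}$ integer points. Membership in $Z$ or in $M(r)$ is decided by linear programming. Membership in $N$ reduces to one such test, or one interval test, for each ancestor, and a box test at the root. Testing whether a set is dissociated costs $2^{O(q)}=\beta^{O(m^{3/2})}$. Step~1 tries $(4KH+1)^d=\beta^{O(m^{3/2})}$ values of $r'$. Finally, $n\le\beta^{5m}$, and all numbers have $\poly(m,\log\beta)$ bits. So each node takes time $\beta^{O(m^{3/2})}$.
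\end{proof}

\subsection{Correctness}

\paragraph{Overview of Analysis.} Fix a solution $x$. We follow a path of nodes that describe $x$ accurately. Along it we maintain a face of the zonotope whose pattern nearly agrees with $x$, and a set $V$ containing almost all columns parallel to that face. Neither is known to the algorithm. The index of $V$ falls by a factor $L$ at each step, so the path must end. We show that it can end only at a node that outputs a point near a solution.

\begin{definition}
A node at depth $t$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] $\sum_{j\notin U}|x_j-y_j|\le2Kt$.
\item[(b)] $Cx_U\in g+N$, and $Kc_j\in N$ for all $j\in U$.
\item[(c)] There is a \emph{certificate}, that is, a pair $(\eta,V)$ with $\eta\in\R^d$ and $V\subseteq G_\eta$ such that
\[
|\{j\in U\setminus G_\eta:x_j\ne\sigma^\eta_j\}|\le R\,(d-\rk G_\eta),\qquad |G_\eta\setminus V|\le k_t,\qquad \ind(V)<\beta^mL^{-t}.
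\]
\end{enumerate}
\end{definition}

The root is good, with certificate $(0,[n])$. No node of depth $T$ is good, because $L^T\ge\beta^m$. Hence Theorem~\ref{thm:list} follows from Lemma~\ref{lem:time} and the next proposition.

\begin{proposition}\label{prop:step}
A good node of depth $t<T$ either has a good child, or outputs a point within Hamming distance $4KT$ of a solution.
\end{proposition}

\paragraph{Detailed Analysis.} The rest of this section proves Proposition~\ref{prop:step}. Choose a certificate $(\eta,V)$ for which $G=G_\eta$ has the least rank. We begin with two observations.

First, suppose that $\theta$ is not orthogonal to all columns in $G$. We claim that
\begin{equation}\label{eq:noface}
|\{j\in V:\theta\cdot c_j\ne0,\ x_j\ne\sigma^\theta_j\}|>R/2 .
\end{equation}
Otherwise take $\eta'=\eta+\eps\theta$ for a small $\eps>0$. Then $G_{\eta'}=\{j\in G:\theta\cdot c_j=0\}$ has smaller rank than $G$. The pattern $\sigma^{\eta'}$ equals $\sigma^\eta$ outside $G$ and $\sigma^\theta$ on $G$. So the number of disagreements in (c) grows by at most $R/2+k_t\le R$. Thus $(\eta',V\cap G_{\eta'})$ is a certificate, contrary to minimality. In particular, (\ref{eq:noface}) implies that $\spn V=\spn G$.

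Second, by (b),
\begin{equation}\label{eq:cand}
\text{if }\hat x\in\{0,1\}^U\text{ differs from }x\text{ in at most }K\text{ places, then }C\hat x_U\text{ is a candidate.}
\end{equation}

We call the certificate \emph{deep} if $Cx_V\pm R_0c_j\in Z(V)$ for all $j\in V$, and \emph{shallow} otherwise.

\begin{lemma}
If the certificate is shallow, then Step~2 creates a good child.
\end{lemma}
\begin{proof}
Some point $Cx_V\pm R_0c_j$ violates a facet inequality of $Z(V)$ within $\spn V$. Let $\theta$ be the outer normal of that facet, scaled so that $\max_{j\in V}|\theta\cdot c_j|=1$. Then $\slack_V(\theta,x)<R_0$. By (\ref{eq:slack}), at most $R_0/\delta=R/2$ indices $j\in V$ have both $|\theta\cdot c_j|>\delta$ and $x_j\ne\sigma^\theta_j$. Comparing with (\ref{eq:noface}), some $j\in V$ has $0<|\theta\cdot c_j|\le\delta$. Lemma~\ref{lem:slab} gives $\ind(V_\theta)\le\ind(V)/L$.

Let $\hat x$ equal $x$ on $V$, $\sigma^\theta$ on $G\setminus V$, and $\sigma^\eta$ on $U\setminus G$. It differs from $x$ in at most $DR+k_t\le K$ places, so $\hat r=C\hat x_U$ is a candidate. Let $r$ be a center that covers $\hat r$, and let $z,U',g',N'$ be as in Step~2 for $r$. We verify the three conditions for this child.

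\emph{Condition (c).} The point $\hat r$ lies on $F_\eta$, and $\slack_G(\theta,\hat x)=\slack_V(\theta,x)<R_0$. Every $v\in M(\hat r)$ has $\hat r\pm v\in F_\eta$, and hence $v\in\spn G$ and $|\theta\cdot v|\le R_0$. By Lemma~\ref{lem:mac}, $M(r)\subseteq2M(\hat r)$. So every $j\in U'$ lies in $G$ and has $|\theta\cdot c_j|\le2R_0/R=\delta$. Thus $U'\cap V\subseteq V_\theta$ and $|U'\setminus V|\le k_t$. It follows that $(0,U'\cap V)$ is a certificate for the child.

\emph{Condition (a).} Apply Lemma~\ref{lem:fiber} to $z$ and $\hat x$. A column in $U\setminus U'$ either lies outside the span of $M(r)$ or has $\|c_j\|_r>1/R$. Therefore
\begin{equation}\label{eq:frozen}
\sum_{j\in U\setminus U'}|\hat x_j-z_j|\le3dR\le K .
\end{equation}
Since $\hat x$ differs from $x$ in at most $K$ places, the sum in (a) grows by at most $2K$.

\emph{Condition (b).} For $j\in U'$ we have $Rc_j\in B(r)$, and so $Kc_j\in3D\cdot B(r)\subseteq N'$. Next, write
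\[
Cx_{U'}-g'=(\hat r-r)-C(\hat x-z)_{U\setminus U'}+C(x-\hat x)_{U'} .
\]
The first term lies in $B(r)/2$. The second lies in $3d\cdot M(r)$ by Lemma~\ref{lem:fiber}, and in $N$ by (\ref{eq:frozen}). So it lies in $3D\cdot B(r)$. The third is a signed sum of at most $k_t\le R$ columns in $U'$, so it lies in $B(r)$. The total lies in $5D\cdot B(r)=N'$.
\end{proof}

From now on suppose that the certificate is deep. Apply Lemma~\ref{lem:layers} to $G$ with $h=2k_t$, and let $i$ be the resulting index. Put
\[
S=G^{(i+h)},\qquad V^\circ=V\cap G^{(i)} .
\]
Since layers have size at most $q$,
\begin{equation}\label{eq:sizes}
|G\setminus S|\le2k_tq(q+1)\le4q^2k_t\le k_T,\qquad |G\setminus V^\circ|\le k_t+4q^2k_t\le k_{t+1} .
\end{equation}
At most $k_t$ of the layers $i+1,\dots,i+h$ meet $G\setminus V$. As $k_t\ge\rho$, we can pick $\rho$ of these layers that lie in $V^\circ$. Call them $E_1,\dots,E_\rho$, and let $E$ be their union. It is disjoint from $S$. Every column in $S$ is a signed sum of each $E_l$. Hence every column in $V^\circ$ is an integer combination of each $E_l$ with $\ell_1$-norm at most $q^2$.

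\begin{lemma}
If $V^\circ$ has a resonance, then Step~3 creates a good child.
\end{lemma}
\begin{proof}
Take a resonance $\xi\in[0,1)^d$ and round it down to $\xi'\in\Xi_d$. Then $|(\xi-\xi')\cdot c_j|\le1/4$ for all $j$. Since $\delta<1/4$, we have $\rnd{\xi'\cdot c_j}=\rnd{\xi\cdot c_j}$ for $j\in V^\circ$.

Consider the child for $\xi'$. Condition (a) is inherited. Condition (b) holds because the new row has entries of absolute value at most $H$. For (c), take the pair $((\eta,0),V^\circ)$. The set $G$ and the pattern $\sigma^\eta$ are unchanged. The dimension grows by one, and the rank of $G$ by at most one. The remaining two requirements follow from (\ref{eq:sizes}) and Lemma~\ref{lem:lift}.
\end{proof}

\begin{lemma}
If $V^\circ$ has no resonance, then Step~1 outputs a point within Hamming distance $4KT$ of a solution.
\end{lemma}
\begin{proof}
By (\ref{eq:cand}), $r=C\sigma^\eta_U+Cx_G$ is a candidate. The certificate is deep and $\spn V=\spn G$, so $r$ lies in the relative interior of $F_\eta$. For this candidate, Step~1 therefore recovers our set $G$ and $\sigma=\sigma^\eta$. It also tries our set $S$. Put
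\[
\mu=\frac12\sum_{j\in E}c_j,\qquad v=Cx_E-\mu,\qquad r'=Cx_S+v .
\]
Then $r'\in\frac12\Z^d$ and $\|r'-Cx_G\|_\infty\le|G\setminus S|H\le KH$. So Step~1 tries $r'$ as well.

We check that $r'\in Z(S)$. Fix $\theta\in\R^d$, and let $\tau=\max_{j\in V}|\theta\cdot c_j|$, with $\tau=0$ if $V$ is empty. Depth gives $\slack_V(\theta,x)\ge R_0\tau$. By (\ref{eq:slack}) and (\ref{eq:sizes}),
\[
\slack_{V\cap S}(\theta,x)\ge(R_0-k_T)\tau=k_T\tau\ge|E|\tau\ge\theta\cdot v .
\]
As $\theta$ was arbitrary, $Cx_{V\cap S}+v\in Z(V\cap S)$. Adding $Cx_{S\setminus V}$ gives $r'\in Z(S)$.

Hence Step~1 finds a vertex $z\in[0,1]^S$ with $Cz_S=r'$. It has at most $d$ fractional coordinates. Let $\bar z$ be its rounding, and put
\[
s=Cx_S+Cx_E-C\bar z_S,\qquad\text{so that}\qquad s-\mu=C(z-\bar z)_S .
\]
Each column in $S$ is a signed sum of $E_1\subseteq V^\circ$. So $s$ lies in the lattice generated by $V^\circ$, and $s-\mu$ is a combination of $V^\circ$ with $\ell_1$-norm at most $dq/2$. Proposition~\ref{prop:fourier}, applied to $V^\circ$, gives $X\in\{0,1\}^E$ with $CX_E=s$.

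Let $x'$ equal $\bar z$ on $S$, $X$ on $E$, and $x$ elsewhere. Then $Cx'_U=Cx_U$, and the first $m$ rows show that $Ax'=b$. Compare $x'$ with the point formed in Step~1, before it is rounded. Their $\ell_1$-distance is at most $2Kt$ outside $U$, at most $DR$ on $U\setminus G$, at most $k_T$ on $G\setminus S$, and at most $d$ on $S$. The total is at most $2KT$. Rounding at most doubles the distance to the integer point $x'$.
\end{proof}

The three lemmas cover all cases. This proves Proposition~\ref{prop:step} and Theorem~\ref{thm:list}.

\section{Solving Integer Programs and Applications}\label{sec:apps}

We use one result from the literature.

\begin{theorem}[\cite{EW20}]\label{thm:ew}
Suppose that (\ref{eq:ip}) is feasible, and let $x^*$ be a vertex of its linear relaxation. Then some integer solution $x$ satisfies $\|x-x^*\|_1\le m(2m\Delta+1)^m$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
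Consider first the problem of finding a solution. Delete zero columns, and merge equal columns by adding their upper bounds. At most $(2\Delta+1)^m$ variables remain. If the relaxation is infeasible, stop. Otherwise compute a vertex $x^*$.

Let $P=m(2m\Delta+1)^m$. By Theorem~\ref{thm:ew} we may restrict each $x_j$ to its feasible values within distance $P$ of $x^*_j$. After a shift, $x_j$ is a sum of at most $2P$ binary variables. The new instance has at most $2P(2\Delta+1)^m\le\beta^{5m}$ variables, and its solutions map back to solutions of the original one.

Run {\tt Build-List} on this instance. For each point $y$ in the list, run the following dynamic program. Process the variables in order, and record the attainable partial sums of $A(x-y)$ that stay in $[-4KT\Delta,4KT\Delta]^m$. If $b-Ay$ is attained at the end, trace back and output $x$. Each run takes time $\beta^{O(m^{3/2})}$, and any output is a solution. If the instance is feasible, some $y$ is within distance $4KT$ of a solution, and the run for this $y$ succeeds.

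Now let $w$ be an objective with $\|w\|_\infty\le\beta^m$. Write $w=\sum_{l=0}^m\beta^lw^{(l)}$ with integer vectors satisfying $\|w^{(l)}\|_\infty<\beta$. Add integer variables $v_0,\dots,v_m$ and the equations $v_l=w^{(l)}\cdot x+\beta v_{l+1}$, where $v_{m+1}=0$. These force $v_0=w\cdot x$, and each $v_l$ has explicit bounds of polynomial bit length. After shifting the new variables, we have a system of the form (\ref{eq:ip}) with $2m+1$ rows and entries at most $\beta$. A binary search on the lower bound of $v_0$ finds the optimum with $\poly(|I|)$ calls to the algorithm above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
In each problem the unknown is a vector $x\in\{0,1\}^n$. The Hamming distance from $x$ to a fixed string is an affine function of $x$ with coefficients $\pm1$. A bound on the imbalance of a set, or on the number of times an element is covered, confines a sum of variables to an interval. With one bounded slack variable per constraint, each problem becomes a system (\ref{eq:ip}) with $m$ rows and $\Delta=1$. For the first two problems we try all $n+1$ values of the optimum. For the last two we use the objective $\pm\sum_jx_j$.
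\end{proof}

\section{Conclusions and Open Problems}

We have shown that upper bounds on the variables do not force a quadratic exponent for integer programs with few constraints. The main tool was a dichotomy for the Fourier transform of a random subset sum, combined with the geometry of zonotopes. The following questions remain.
\begin{itemize}
\item Can (\ref{eq:ip}) be solved in time $(2m\Delta)^{O(m)}\poly(|I|)$? For $\Delta=1$ this would match the lower bound of~\cite{KPW20}.
\item Does Theorem~\ref{thm:main} hold for objectives with arbitrarily large coefficients? Our reduction needs one row for each digit of the objective.
\item Does the method extend to combinatorial $n$-fold programs~\cite{KKM20}? This would cover Closest String over arbitrary alphabets.
\end{itemize}

\end{document}
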